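\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref,fullpage}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\dF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\veps}{\varepsilon}

\title{Kazhdan groups with strongly convergent representations\\ by signed permutation matrices}
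\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct infinite groups with Kazhdan's property (T) which have a sequence of representations by
signed permutation matrices converging strongly to the regular representation. Hence property (T), although
it makes every finite dimensional unitary representation locally rigid, does not prevent a group from being
purely matricial field, even if the representations are required to have finite image.

The groups are nilpotent extensions of hyperbolic Kazhdan groups, and their representations are random
lifts built from expander codes. The proof of convergence combines a factorization of the resolvent along
geodesics with the trace method. As a byproduct, we obtain $2$-lifts of Schreier graphs of a Kazhdan group
whose new eigenvalues converge to the spectrum of its Cayley graph.
\end{abstract}

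\section{Introduction}

\subsection{Strongly convergent representations}

Let $\Gamma$ be a countable group and let $\lambda$ be its left regular representation on $\ell^2(\Gamma)$.
We extend every unitary representation of $\Gamma$ linearly to the group algebra $\dC[\Gamma]$.

\begin{definition}[Strong convergence]\label{def:strong}
A sequence of homomorphisms $\pi_n:\Gamma\to U(d_n)$ \emph{converges strongly} to $\lambda$ if
$d_n^{-1}\tr \pi_n(\gamma)\to0$ for all $\gamma\neq e$, and
$$
\lim_{n\to\infty}\|\pi_n(z)\|=\|\lambda(z)\|\qquad\hbox{for all } z\in\dC[\Gamma].
$$
If such a sequence exists, $\Gamma$ is \emph{purely matricial field} (PMF). If the $\pi_n$ can moreover be
chosen with finite image, $\Gamma$ is \emph{purely finite field} (PFF).
\end{definition}

The terminology comes from \cite{MdlS} and \cite{GKMP}. Free groups are PMF by the theorem of Haagerup and
Thorbj{\o}rnsen \cite{HT}, and Collins and Male \cite{CM} showed that Haar unitary matrices may be used.
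Bordenave and Collins \cite{BC} proved that random permutation matrices converge strongly once the constant
vector is removed, so that free groups are PFF; see \cite{CGTV} for a second proof. Strongly convergent
representations were then found for limit groups by Louder and Magee \cite{LM}, and for the groups which
virtually embed in a right-angled Artin group by Magee and Thomas \cite{MT}. Uniformly random actions of
surface groups are treated in \cite{MPvH}. More recently, Gao, Kunnawalkam Elayavalli, Manzoor and Patchell
\cite{GKMP} proved that both properties pass to certain amalgams and graph products, and in particular that
virtually special groups are PFF. Gao, Kunnawalkam Elayavalli and Mj \cite{GKM} added several families of
semidirect products and wreath products. We refer to \cite{Magee} for a survey and for applications to
spectral geometry.

\subsection{Rigidity}

The group $\Gamma$ has \emph{property (T)}, or is a \emph{Kazhdan group}, if each of its unitary
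representations with almost invariant vectors has a non-zero invariant vector. To our knowledge, no infinite
Kazhdan group was known to be PMF. In the other direction, Magee and de la Salle \cite{MdlS} proved that the
Kazhdan group $\mathrm{SL}_4(\dZ)$ is not PMF, although it is residually finite. They raised the problem of
the relation between the two properties. Its basic form is the following: \emph{can an infinite Kazhdan
group be PMF?}

It matters here that the $\pi_n$ in Definition \ref{def:strong} are homomorphisms. If they are only asked to
be asymptotically multiplicative, one obtains the weaker MF property of Blackadar and Kirchberg \cite{BK} for
the reduced $C^*$-algebra. Genuine representations of a Kazhdan group are scarce. Up to equivalence there are
finitely many in each dimension \cite{Wang}, so none of them can be deformed. Moreover, a finite index
subgroup of a Kazhdan group neither maps onto a non-trivial free group nor splits as an amalgam. Thus the
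sources of randomness used in the above works are not available.

\subsection{Main result}

Let $\Lambda$ be an infinite hyperbolic group with property (T), and let $|\cdot|$ be the word length for a
finite generating set $S$. We assume that there are $\kappa>0$ and normal subgroups $\Lambda_n$ of finite
index $N_n\to\infty$ such that
\begin{equation}\label{eq:girth}
|w|>\kappa\log N_n\qquad\hbox{for all } w\in\Lambda_n\setminus\{e\}.
\end{equation}
This is automatic if $\Lambda$ is a subgroup of $\mathrm{GL}_d(\dZ)$. Indeed, let $\Lambda_n$ be the kernel
of the reduction modulo $n\geq3$. Then $N_n\leq n^{d^2}$, while an element $w\ne e$ of $\Lambda_n$ has an entry
of size at least $n-1$, so that $|w|\geq c\log(n-1)$ for some $c>0$.

For a concrete example, take the group of $3\times3$ matrices over the Hamilton quaternions with coefficients
in $\dZ[\sqrt2]$ which preserve the form $|x_1|^2+|x_2|^2-\sqrt2\,|x_3|^2$. It is a subgroup of
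$\mathrm{GL}_{24}(\dZ)$ and a cocompact lattice in $\mathrm{Sp}(2,1)$. It is therefore hyperbolic, and it has
property (T) by Kostant's theorem, see \cite[Section 3.3 and Theorem 1.7.1]{BHV}.

A \emph{signed permutation matrix} is the product of a permutation matrix and of a diagonal matrix with
diagonal entries $\pm1$.

\begin{theorem}\label{th:main}
Let $\Lambda$ be an infinite hyperbolic Kazhdan group which satisfies \eqref{eq:girth}. There is an extension
$$
1\to K\to\Gamma\to\Lambda\to1,
$$
with $K$ nilpotent of class at most $2$ and of exponent at most $4$, such that
\begin{enumerate}[(i)]
\item $\Gamma$ has property (T);
\item $\Gamma$ has a sequence of representations by signed permutation matrices which converges strongly to
its regular representation.
\end{enumerate}
In particular, there exist infinite Kazhdan groups which are PFF, and hence PMF.
\end{theorem}

Both the subgroup $K$ and the signs are needed in our proof. We do not decide whether $\Lambda$ itself is
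PMF, nor whether an infinite Kazhdan group can have permutation representations which converge strongly on the
orthogonal of the constants.

\subsection{New eigenvalues of lifts}

A representation by signed permutation matrices of size $d$ is the same thing as an action on the $2d$
vectors $\pm e_1,\ldots,\pm e_d$ which commutes with the change of sign. The Schreier graph of this action is a
$2$-lift of the Schreier graph of the action on the $d$ pairs $\{\pm e_i\}$. The \emph{new eigenvalues} of the
lift are those of its adjacency operator on odd functions, and the odd functions carry the representation we
started from. For a self-adjoint $z$, the convergence of the norms of all polynomials in $\pi_n(z)$ gives the
convergence of its spectrum. Theorem \ref{th:main} has thus the following consequence.

\begin{corollary}\label{cor:lift}
There are an infinite Kazhdan group $\Gamma$ and two-to-one equivariant maps $\Omega'_n\to\Omega_n$ between
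finite $\Gamma$-sets with the following property. For every finite symmetric generating set of $\Gamma$, the set
of new eigenvalues of the Schreier graph of $\Omega'_n$ converges in the Hausdorff distance to the spectrum of
the Cayley graph of $\Gamma$.
\end{corollary}

\subsection{Brief overview}

We put independent random signs on the edges of the Cayley graph of $\Lambda/\Lambda_n$. The resulting signed
permutation matrices cannot come from a fixed Kazhdan group, since changing one sign is a small deformation.
Our first task is to make them rigid while keeping them random. Each relator of $\Lambda$ evaluates to a
diagonal matrix of signs. We add finitely many generators, which act by Pauli matrices according to the words of
an expander code, and we write each of these diagonal matrices as a product of six commutators of the new
generators. The large rate of the code makes this possible for \emph{every} choice of signs. The large distance
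of the code gives property (T).

Our second task is to exclude outliers. We follow the idea of Bordenave and Collins \cite{BC}. They use ratios
of entries of the resolvent on the universal covering tree as matrix weights for non-backtracking paths. In an
expected trace, the paths which matter run twice along each of their segments, and the sum of the squared
weights is controlled on the tree. In our setting, the geodesics of $\Lambda$ replace the non-backtracking
paths. The entries of the resolvent are replaced by its blocks on balls of logarithmic radius, and a segment
counts as visited twice when another segment passes nearby.

The group and its random representations are defined in Section \ref{sec:model}, where Theorem \ref{th:main} is
reduced to Theorem \ref{th:T} on property (T) and Theorem \ref{th:norm} on operator norms. These two
statements are proved in Sections \ref{sec:T} and \ref{sec:norm}. Two lemmas on codes are postponed to
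Section \ref{sec:aux}.

\paragraph{Notation}
We write $[m]=\{1,\ldots,m\}$, and $\dF_2$ is the field with two elements. We fix a finite presentation
$\Lambda=\langle S\mid\cR\rangle$, whose relators have length at most $p$, and we set $G_n=\Lambda/\Lambda_n$.
For $G=\Lambda$ or $G=G_n$, we denote by $X(G)$ the complex with vertex set $G$, edge set $G\times S$ and set
of cells $G\times\cR$. The edge $(x,s)$ joins $x$ to $xs$, and the boundary $\partial(x,r)$ of the cell $(x,r)$
is the closed path which starts at $x$ and reads $r$. The graph distance is $d(\cdot,\cdot)$ and $B(x,R)$ is
the set of vertices at distance at most $R$ from $x$. It has at most $\Delta^R$ elements, where $\Delta=2|S|+1$.

A path $c$ defines a chain with coefficients in $\dF_2$, the sum of its edges. If $\varphi$ is an
$\dF_2$-valued function on the edges, $\varphi(c)$ is its sum along $c$. For a closed path, $\Area(c)$ is the
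least number of cells whose boundaries add up to $c$ modulo $2$. It is infinite if there is no such set of cells.

\section{The group and its representations}\label{sec:model}

\subsection{Expander codes}

We use the codes of Tanner \cite{Tanner} and of Sipser and Spielman \cite{SS}. The next lemma provides their
two ingredients.

\begin{lemma}\label{le:local}
There exist $m\geq1$, elements $g_1,\ldots,g_m$ of $\Lambda$ and a subspace $C_0\subset\dF_2^m$ such that
\begin{enumerate}[(i)]
\item $\|\frac1m\sum_i\theta(g_i)\|\leq1/200$ for every unitary representation $\theta$ of $\Lambda$ without
non-zero invariant vector;
\item $\dim C_0\geq5m/6$, and every non-zero vector of $C_0$ has at least $m/100$ non-zero coordinates.
\end{enumerate}
\end{lemma}

For $G=\Lambda$ or $G=G_n$, let $\cC(G)$ be the space of functions $b:G\times[m]\to\dF_2$ such that
\begin{equation}\label{eq:code}
\big(b(x,i)\big)_{i\in[m]}\in C_0\quad\hbox{and}\quad\big(b(xg_i^{-1},i)\big)_{i\in[m]}\in C_0
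\qquad\hbox{for all }x\in G.
\end{equation}
The group $G$ acts linearly on $\cC(G)$ by $(gb)(x,i)=b(g^{-1}x,i)$.

On $G_n$, the conditions \eqref{eq:code} are at most $mN_n/3$ linear equations, so
$\dim\cC(G_n)\geq2mN_n/3$. Hence, for some $i\in[m]$, the map $b\mapsto b(\cdot,i)$ has rank at least $2N_n/3$.
We pass to a subsequence along which $i$ is constant, and we renumber the coordinates. From now on, for all $n$,
\begin{equation}\label{eq:rank}
\dim\{b(\cdot,1):b\in\cC(G_n)\}\geq 2N_n/3.
\end{equation}
This is enough to recover any product of two functions from three products of codewords.

\begin{lemma}\label{le:product}
For every $n$, there are linear maps $E_t,E'_t:\dF_2^{G_n}\to\cC(G_n)$, $t\in[3]$, such that for all
$f,f'\in\dF_2^{G_n}$ and $x\in G_n$,
$$
f(x)f'(x)=\sum_{t=1}^3(E_tf)(x,1)\,(E'_tf')(x,1).
$$
\end{lemma}

\subsection{Configurations}

We set $J=\cR\times[2]\times[3]$ and, for $r\in\cR$, $J_r=\{r\}\times[2]\times[3]$. Let
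$V=(\dC^2)^{\otimes J}$ and $D=\dim V$. For $j\in J$, let $\sX_j$ and $\sZ_j$ be the operators on $V$ which act on
the $j$-th factor by
$$
\begin{pmatrix}0&1\\1&0\end{pmatrix}\qquad\hbox{and}\qquad\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
$$
They generate a finite group $\cP$ of signed permutation matrices. It has exponent $4$ and commutator subgroup
$\{\pm1\}$, and $[\sX_j,\sZ_j]=-1$.

\begin{definition}[Configurations]\label{def:conf}
Let $G=\Lambda$ or $G=G_n$. A \emph{configuration} $\omega$ on $G$ consists of a function
$\varphi:G\times S\to\dF_2$ and of elements $b_j,b'_j\in\cC(G)$, $j\in J$, such that for every cell $(x,r)$,
\begin{equation}\label{eq:curv}
\varphi(\partial(x,r))=\sum_{j\in J_r}b_j(x,1)\,b'_j(x,1).
\end{equation}
\end{definition}

Let $F$ be the free group on the letters $u_s$, $a_{j,i}$ and $a'_{j,i}$, where $s\in S$, $j\in J$ and
$i\in[m]$. A configuration $\omega$ on $G$ defines a unitary representation $\pi_\omega$ of $F$ on
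$\ell^2(G;V)$ by
\begin{align*}
(\pi_\omega(u_s)\psi)(x)&=(-1)^{\varphi(x,s)}\psi(xs),\\
(\pi_\omega(a_{j,i})\psi)(x)&=\sX_j^{\,b_j(x,i)}\psi(x),\\
(\pi_\omega(a'_{j,i})\psi)(x)&=\sZ_j^{\,b'_j(x,i)}\psi(x).
\end{align*}
If $G=G_n$, these are signed permutation matrices of size $DN_n$.

\begin{definition}\label{def:Gamma}
The group $\Gamma$ is the quotient of $F$ by the intersection of the kernels of the $\pi_\omega$, over all $n$
and all configurations $\omega$ on $G_n$.
\end{definition}

By construction, $\Gamma$ is finitely generated and residually finite. Let $\gamma\mapsto\bar\gamma$ be the
homomorphism from $F$ onto $\Lambda$ which sends $u_s$ to $s$ and the other letters to $e$. We have
\begin{equation}\label{eq:W}
(\pi_\omega(\gamma)\psi)(x)=W_\omega(x,\gamma)\,\psi(x\bar\gamma)\qquad\hbox{for some }W_\omega(x,\gamma)\in\cP .
\end{equation}
If $\gamma$ is trivial in $\Gamma$, then $\bar\gamma$ lies in every $\Lambda_n$, and $\bar\gamma=e$ by
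\eqref{eq:girth}. We thus get a surjection $\Gamma\to\Lambda$, and we call $K$ its kernel. The maps
$\gamma\mapsto W_\omega(x,\gamma)$ are homomorphisms from $K$ to $\cP$ which separate points. It follows that $K$
is nilpotent of class at most $2$ and has exponent at most $4$.

\begin{theorem}\label{th:T}
The group $\Gamma$ has property (T).
\end{theorem}

A configuration $\omega$ on $G_n$ pulls back to a configuration $\tilde\omega$ on $\Lambda$, and
$W_{\tilde\omega}(x,\gamma)=W_\omega(x\Lambda_n,\gamma)$. Hence $\pi_{\tilde\omega}$ is also a representation of
$\Gamma$. It will play the role of the operator on the universal covering tree.

\begin{lemma}\label{le:lift}
For every configuration $\omega$ on $G_n$ and every $z\in\dC[\Gamma]$, we have
$\|\pi_{\tilde\omega}(z)\|\leq\|\lambda(z)\|$.
\end{lemma}

\begin{proof}
By \eqref{eq:W}, $\Gamma$ permutes transitively the summands of $\ell^2(\Lambda;V)=\bigoplus_{x\in\Lambda}V$,
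with stabilizer $K$. So $\pi_{\tilde\omega}$ is induced from a unitary representation of $K$. Since $K$ is
amenable, the latter is weakly contained in the regular representation of $K$. Induction preserves weak
containment, so $\pi_{\tilde\omega}$ is weakly contained in $\lambda$, which gives the inequality. See
\cite[Theorems G.3.2, F.3.5 and F.4.4]{BHV}.
\end{proof}

\subsection{Random configurations}

\begin{definition}[Random configuration]\label{def:random}
Let $\varphi$ be uniformly distributed on $\dF_2^{G_n\times S}$. Given $\varphi$, choose independently for each
cell $\sigma\in G_n\times\cR$ a vector $(f_1(\sigma),f'_1(\sigma),f_2(\sigma),f'_2(\sigma))\in\dF_2^4$, uniformly
among the solutions of
$$
f_1(\sigma)f'_1(\sigma)+f_2(\sigma)f'_2(\sigma)=\varphi(\partial\sigma).
$$
For $j=(r,\iota,t)\in J$, set $b_j=E_t(f_\iota(\cdot,r))$ and $b'_j=E'_t(f'_\iota(\cdot,r))$. We denote by
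$\omega_n$ the resulting family $(\varphi,b_j,b'_j)$.
\end{definition}

Lemma \ref{le:product} shows that \eqref{eq:curv} holds, so $\omega_n$ is a configuration on $G_n$. The next
statement is the analytic core of the paper.

\begin{theorem}\label{th:norm}
For all $z\in\dC[\Gamma]$, $\veps>0$ and $\beta>0$, we have for $n$ large enough
$$
\dP\big(\|\pi_{\omega_n}(z)\|\geq\|\lambda(z)\|+\veps\big)\leq N_n^{-\beta}.
$$
\end{theorem}

\subsection{Proof of Theorem \ref{th:main}}

The structure of $K$ was described above, and (i) is Theorem \ref{th:T}. We prove (ii). Let $z_1,z_2,\ldots$ be
the elements of $\dC[\Gamma]$ with Gaussian rational coefficients. They are dense for the $\ell^1$ norm. By
Theorem \ref{th:norm}, for each $n$ there is a representation $\pi_n$ of $\Gamma$ by signed permutation matrices
such that $\|\pi_n(z_i)\|\leq\|\lambda(z_i)\|+1/n$ for all $i\leq n$. Thus
$\limsup_n\|\pi_n(z)\|\leq\|\lambda(z)\|$ for all $z$. In other words, $(\pi_n)$ defines a $*$-homomorphism from
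the reduced $C^*$-algebra of $\Gamma$ to the algebra of bounded sequences of matrices modulo null sequences.
Since $*$-homomorphisms are completely contractive, for every finite dimensional unitary representation $\theta$
of $\Gamma$,
$$
\limsup_{n\to\infty}\|(\theta\otimes\pi_n)(z)\|\leq\|(\theta\otimes\lambda)(z)\|=\|\lambda(z)\|.
$$
The equality holds because $\theta\otimes\lambda$ is a multiple of $\lambda$.

Let $(\Gamma_j)$ be a decreasing sequence of normal subgroups of finite index of $\Gamma$ with trivial
intersection, and let $\theta_j$ be the permutation representation on $\Gamma/\Gamma_j$. We choose $n_j$ so
large that $\pi'_j=\theta_j\otimes\pi_{n_j}$ satisfies $\|\pi'_j(z_i)\|\leq\|\lambda(z_i)\|+1/j$ for all
$i\leq j$. Then $\pi'_j$ takes its values in signed permutation matrices, and
$\limsup_j\|\pi'_j(z)\|\leq\|\lambda(z)\|$ for all $z$.

For $\gamma\neq e$ and $j$ large, we have $\tr\theta_j(\gamma)=0$ and therefore $\tr\pi'_j(\gamma)=0$. By taking
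normalized traces, we get for every integer $q\geq1$,
$$
\liminf_{j\to\infty}\|\pi'_j(z)\|\geq\langle\delta_e,\lambda(z^*z)^q\delta_e\rangle^{1/2q}.
$$
The canonical trace is faithful on the reduced $C^*$-algebra, so the right-hand side tends to $\|\lambda(z)\|$
as $q\to\infty$. Hence $(\pi'_j)$ converges strongly to $\lambda$. \qed

\section{Proof of Theorem \ref{th:T}}\label{sec:T}

Recall that a pair $(H,L)$, with $L$ a subgroup of $H$, has \emph{relative property (T)} if every unitary
representation of $H$ with almost invariant vectors has a non-zero $L$-invariant vector. We use the following
result of Chatterji, Witte Morris and Shah.

\begin{theorem}[{\cite[Theorem 1.2]{CWS}}]\label{th:CWS}
Let $L$ be a nilpotent normal subgroup of a countable group $H$. If $(H/[L,L],L/[L,L])$ has relative property
(T), then so does $(H,L)$.
\end{theorem}

It remains to study the abelian group $K/[K,K]$. As is customary, we do so through the invariant measures on its
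dual, see \cite{Burger,CT}. For finite groups, the link between invariant codes of large distance and expansion
of abelian extensions goes back to Alon, Lubotzky and Wigderson \cite{ALW}.

\subsection{Invariant random codewords}

The first lemma is the distance bound of Sipser and Spielman \cite{SS}, written for a measure preserving action.
Let $A=\{b\in\cC(\Lambda):b(e,\cdot)\neq0\}$.

\begin{lemma}\label{le:dense}
Let $\nu$ be an ergodic $\Lambda$-invariant probability measure on $\cC(\Lambda)$ which is not the Dirac mass at
$0$. Then $\nu(A)\geq1/200$.
\end{lemma}

\begin{proof}
Let $A'$ be the set of $b$ such that $(b(g_i^{-1},i))_{i\in[m]}\neq0$, and let
$\alpha=\max(\nu(A),\nu(A'))$. The translates of $A$ cover $\cC(\Lambda)\setminus\{0\}$, so $\alpha>0$. By
invariance, we may set
$$
q=\frac1m\sum_i\nu\big(b(e,i)=1\big)=\frac1m\sum_i\nu\big(b(g_i^{-1},i)=1\big).
$$
From \eqref{eq:code} and Lemma \ref{le:local}(ii), we get $q\geq\alpha/100$. On the other hand, $b(e,i)=1$
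implies that $b\in A\cap g_iA'$. By ergodicity, Lemma \ref{le:local}(i) applies to the functions of mean zero in
$L^2(\nu)$. We find
$$
q\leq\frac1m\sum_i\nu(A\cap g_iA')\leq\nu(A)\nu(A')+\frac{\sqrt{\nu(A)\nu(A')}}{200}
\leq\alpha\Big(\nu(A)+\frac1{200}\Big).
$$
The claim follows by comparing the two bounds on $q$.
\end{proof}

\subsection{The abelianization of $K$}

The group $\cM=K/[K,K]$ is a $\Lambda$-module under conjugation. We call \emph{lamps} the finitely many
elements $a_{j,i}$ and $a'_{j,i}$ of $K$, as well as their images in $\cM$. Their squares are trivial.

The group $K$ is normally generated in $\Gamma$ by the lamps and by the words $r(u)$, $r\in\cR$, obtained by
replacing each letter $s$ of $r$ by $u_s$. The operator $\pi_\omega(r(u))$ is the multiplication by
$(-1)^{\varphi(\partial(x,r))}$. Therefore \eqref{eq:curv} gives the identity
$$
r(u)=\prod_{j\in J_r}[a_{j,1},a'_{j,1}]\qquad\hbox{in }\Gamma.
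$$
In particular $r(u)\in[K,K]$. So $\cM$ is a vector space over $\dF_2$, spanned by the translates of the lamps.
Let $\widehat\cM=\mathrm{Hom}(\cM,\dF_2)$ be its compact dual, and let $\cA\subset\widehat\cM$ be the set of
forms which are non-zero on at least one lamp.

\begin{lemma}\label{le:dual}
Every $\Lambda$-invariant probability measure $\nu$ on $\widehat\cM\setminus\{0\}$ satisfies $\nu(\cA)\geq1/200$.
\end{lemma}

\begin{proof}
Let $u$ be a word in the letters $u_s^{\pm1}$, with image $g\in\Lambda$. As $W_\omega(x,u)$ is a scalar,
$\pi_\omega(ua_{j,i}u^{-1})$ is the multiplication by $\sX_j^{\,b_j(xg,i)}$. Since $b_j$ satisfies
\eqref{eq:code} in every configuration, we deduce that for all $g\in\Lambda$ and $(c_i)\in C_0^\perp$,
$$
\sum_ic_i\,(g\cdot a_{j,i})=0\qquad\hbox{and}\qquad\sum_ic_i\,(gg_i^{-1}\cdot a_{j,i})=0\qquad\hbox{in }\cM.
$$
Hence, for $\chi\in\widehat\cM$, the function $(g,i)\mapsto\chi(g\cdot a_{j,i})$ belongs to $\cC(\Lambda)$. The
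same holds with $a'_{j,i}$. We obtain $2|J|$ continuous equivariant maps from $\widehat\cM$ to $\cC(\Lambda)$,
and they vanish simultaneously only at $\chi=0$.

By the ergodic decomposition, we may assume that $\nu$ is ergodic. Its image under one of these maps is then an
ergodic measure other than the Dirac mass at $0$. The preimage of $A$ is contained in $\cA$, and we conclude by
Lemma \ref{le:dense}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:T}]
We first check that $(\Gamma/[K,K],\cM)$ has relative property (T). Suppose that a representation $\theta$ of
$\Gamma/[K,K]$ has a sequence of almost invariant unit vectors $(\xi_k)$ and no non-zero $\cM$-invariant vector.
Let $\nu_k$ be the spectral measure of $\xi_k$ on $\widehat\cM$, so that
$\langle\xi_k,\theta(v)\xi_k\rangle=\int(-1)^{\chi(v)}d\nu_k(\chi)$ for $v\in\cM$. Then $\nu_k(\{0\})=0$. For a
lamp $a$, we have $4\nu_k(\chi(a)=1)=\|\theta(a)\xi_k-\xi_k\|^2$, so $\nu_k(\cA)\to0$. The spectral measure of
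$\theta(\gamma)\xi_k$ is $\bar\gamma\nu_k$, so $g\nu_k-\nu_k\to0$ in total variation for every $g\in\Lambda$.

Let $\mu$ be a convex combination, with positive weights, of all the measures $g\nu_k$. It is a quasi-invariant
probability measure on $\widehat\cM\setminus\{0\}$. In the associated unitary representation of $\Lambda$ on
$L^2(\mu)$, the element $g$ sends the unit vector $\psi_k=(d\nu_k/d\mu)^{1/2}$ to $(d(g\nu_k)/d\mu)^{1/2}$. Since
$|\sqrt s-\sqrt t|^2\leq|s-t|$, the vectors $\psi_k$ are almost invariant. As $\Lambda$ has property (T), for $k$
large there are invariant unit vectors $\psi'_k$ with $\|\psi_k-\psi'_k\|\to0$, see
\cite[Proposition 1.1.9]{BHV}. Then $|\psi'_k|^2\mu$ is an invariant probability measure on
$\widehat\cM\setminus\{0\}$, and the mass that it gives to $\cA$ tends to $0$. This contradicts Lemma
\ref{le:dual}.

By Theorem \ref{th:CWS}, the pair $(\Gamma,K)$ has relative property (T). Consider now a representation of
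$\Gamma$ with almost invariant vectors. The space of $K$-invariant vectors is a subrepresentation, and its
orthogonal complement has no almost invariant vectors. So this space has almost invariant vectors. It is a
representation of the Kazhdan group $\Lambda$, hence it contains a non-zero invariant vector.
\end{proof}

\section{Proof of Theorem \ref{th:norm}}\label{sec:norm}

\subsection{Overview of the proof}\label{subsec:over}

We write $G=G_n$, $N=N_n$ and $\omega=\omega_n$. We fix a self-adjoint element $z=\sum_\gamma z_\gamma\gamma$ of
$\dC[\Gamma]$, written as a sum over words of length at most $L\geq1$ in the letters of $F$, such that
$$
\rho=\|\lambda(z)\|<1 .
$$
We set $T=\pi_\omega(z)$ and $\tilde T=\pi_{\tilde\omega}(z)$. We view $\tilde T$ as a matrix indexed by
$\Lambda$, with entries $\tilde T_{xy}\in\mathrm{End}(V)$. For every configuration, $\|\tilde T\|\leq\rho$ by
Lemma \ref{le:lift}. Moreover, $\tilde T_{xy}=0$ if $d(x,y)>L$, and $\tilde T_{wx,wy}=\tilde T_{xy}$ for
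$w\in\Lambda_n$. Theorem \ref{th:norm} will follow from the next estimate by the method of F\"uredi and
Koml\'os \cite{FK}.

\begin{proposition}\label{prop:trace}
Let $\alpha>0$ and $k=2\lceil\alpha\log N\rceil$. Then $\dE\tr T^k\leq N\exp(O(k^{2/3}))$.
\end{proposition}

In the rest of this section, $n$ is large and the implicit constants depend on $\Gamma$, $z$ and $\alpha$ only.
We use the parameters
$$
R=\lceil k^{2/3}\rceil,\qquad \ell=\Big\lfloor\frac{\kappa\log N}2\Big\rfloor,\qquad
M=\Big\lceil\frac{Lk}{\ell}\Big\rceil .
$$
Thus $M=O(1)$ and $2R\leq\ell$. The radius $R$ is chosen so that $R\ll k\ll R^2$.

We need three standard properties of the hyperbolic group $\Lambda$, see \cite[Sections III.H.1 and III.H.2]{BH}.
There is an integer $\delta\geq1$ such that, in $X(\Lambda)$:
\begin{enumerate}[(H1)]
\item if two geodesics have the same endpoints, each vertex of one is within distance $\delta$ of a vertex of the
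other;
\item for $q\geq1$, a path of length at most $q$ from $x$ to $y$ passes within distance $\delta\log_2q+1$ of each
vertex of a geodesic from $x$ to $y$;
\item a closed path of length $q$ has area at most $\delta q$.
\end{enumerate}
We also record a consequence of \eqref{eq:girth}. If $x,y\in\Lambda$ and $d(x,y)\leq\ell$, then $y$ is the only
element of $y\Lambda_n$ in $B(x,\ell)$. Hence the images of $x$ and $y$ in $G$ are at distance $d(x,y)$, and the
geodesics between them are the images of the geodesics from $x$ to $y$.

Let $\cD\subset\Lambda$ be a set of representatives of $G$. From \eqref{eq:W},
\begin{equation}\label{eq:unfold}
\tr T^k=\sum_{x\in\cD}\ \sum_{w\in\Lambda_n,\,|w|\leq Lk}\tr\,(\tilde T^k)_{x,xw}.
\end{equation}
For each $w$ we fix a geodesic word. It defines a geodesic from $x$ to $xw$, whose image in $X(G)$ is a closed
path $c(x,w)$. We estimate \eqref{eq:unfold} in four steps.

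\begin{enumerate}[(i)]
\item {\em Average over the signs (Subsection \ref{subsec:avg}):} the expected weight of a closed path is
exponentially small in its area.
\item {\em Decompose the paths (Subsection \ref{subsec:path}):} either $c(x,w)$ has area of order $R^2$ at least,
or it can be cut into $2M$ segments, each of which ends near an earlier segment or starts near a later one.
\item {\em Factorize the resolvent (Subsection \ref{subsec:res}):} the entry $(\tilde T^k)_{x,xw}$ is bounded by a
product of weights, one for each segment, and these weights are square summable.
\item {\em Sum over the paths (Subsection \ref{subsec:sum}):} after the Cauchy--Schwarz inequality, half of the
weights are summed forward in time and the other half backward.
\end{enumerate}

\begin{remark}
Step (iii) extends to hyperbolic groups the use of the matrices $G_{oo}^{-1}G_{og}$ in \cite[Section 3]{BC}, and
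step (iv) corresponds to the summation over twice visited segments in \cite[Section 4]{BC}. Step (iii) is also
related to the inequalities of Ancona \cite{Ancona} for positive kernels, but it keeps the cancellations inside
each segment. Random signs on a fixed large graph were studied by Bilu and Linial \cite{BL}. Sharp bounds for
locally tree-like graphs are due to Mohanty, O'Donnell and Paredes \cite{MOP} and, with matrix weights, to
O'Donnell and Wu \cite{OW}. Our graphs are not locally tree-like. Besides, the lamps depend on the signs in a
non-local way, so a path which uses an edge only once may have a non-zero expected weight. This is why we work
with areas rather than with multiplicities of edges.
\end{remark}

\subsection{Estimate on random configurations}\label{subsec:avg}

\begin{lemma}\label{le:avg}
Let $\gamma$ be a word of length at most $q$ in the letters of $F$, with $\bar\gamma\in\Lambda_n$. Let $x\in G$,
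and let $c$ be the closed path of $X(G)$ which starts at $x$ and follows the letters $u_s^{\pm1}$ of $\gamma$. Then
$$
|\dE\tr W_\omega(x,\gamma)|\leq D\,2^q\,3^{-\Area(c)}.
$$
\end{lemma}

\begin{proof}
The matrix $W_\omega(x,\gamma)$ is $(-1)^{\varphi(c)}$ times a product of at most $q$ factors $Y^\eta$. In each
factor, $Y$ is a deterministic matrix among the $\sX_j,\sZ_j$, and $\eta$ is a deterministic coordinate of one of
the codewords $b_j,b'_j$. By Definition \ref{def:random}, $\eta$ is a fixed linear form in the vectors
$v_\sigma=(f_1(\sigma),f'_1(\sigma),f_2(\sigma),f'_2(\sigma))$. We expand the product using
$$
Y^\eta=\frac{1+Y}2+(-1)^\eta\,\frac{1-Y}2 .
$$
This gives at most $2^q$ terms. Each of them is a deterministic product of projections, whose trace is at most $D$
in absolute value, multiplied by a sign of the form
$$
\xi=(-1)^{\varphi(c)}\prod_{\sigma\in U}(-1)^{l_\sigma(v_\sigma)}.
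$$
Here $U$ is a deterministic set of cells and the $l_\sigma$ are non-zero linear forms on $\dF_2^4$. It suffices to
show that $|\dE\xi|\leq3^{-\Area(c)}$.

Let $\mathsf q(v)=v_1v_2+v_3v_4$ on $\dF_2^4$. Its two level sets have $10$ and $6$ elements. For a non-zero
linear form $l$, we have $\sum_v(-1)^{l(v)}=0$ and $\sum_v(-1)^{l(v)+\mathsf q(v)}=\pm4$. So the sum of $(-1)^l$
over each level set is $\pm2$, and its average is at most $1/3$ in absolute value. By conditional independence,
$$
\dE[\xi\mid\varphi]=(-1)^{\varphi(c)}\prod_{\sigma\in U}\vartheta_\sigma(\varphi(\partial\sigma))
$$
for some functions $\vartheta_\sigma:\dF_2\to[-1/3,1/3]$.

If the chain $c$ is not in the span of the chains $\partial\sigma$, $\sigma\in U$, then $\varphi(c)$ is uniform
and independent of $(\varphi(\partial\sigma))_{\sigma\in U}$, and $\dE\xi=0$. Otherwise $|U|\geq\Area(c)$, and
$|\dE\xi|\leq3^{-|U|}\leq3^{-\Area(c)}$.
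\end{proof}

\subsection{Path decomposition}\label{subsec:path}

In this subsection, $c=c(x,w)$ is one of the closed paths in \eqref{eq:unfold}. We denote its successive vertices
by $v_0,\ldots,v_q$, where $q=|w|\leq Lk$. Since $c$ is the image of a geodesic,
\begin{equation}\label{eq:locgeo}
d(v_s,v_t)=|s-t|\qquad\hbox{whenever }|s-t|\leq\ell .
\end{equation}

\begin{definition}[Isolated times]
A time $t$ is \emph{isolated} if $R<t<q-R$ and $d(v_s,v_t)>R$ for all $0\leq s\leq q$ with $|s-t|>R$. We denote
by $\cW$ the set of pairs $(x,w)$ in \eqref{eq:unfold} such that $c(x,w)$ has no isolated time.
\end{definition}

The proof of the next lemma is a variant of the classical lower bound for a filling area by means of two distance
functions, compare \cite[Section 6.8]{Gromov}.

\begin{lemma}\label{le:area}
If $c$ has an isolated time, then $\Area(c)\geq R^2/(2p^2)$.
\end{lemma}

\begin{proof}
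Let $t$ be isolated. For $v\in G$, set $f(v)=d(v,v_{t-R})$ and $g(v)=d(v,v_t)$. Let $i,j$ be integers with
$0\leq i\leq j<R$. Let $H_{ij}$ be the set of edges of $X(G)$ whose endpoints $u,v$, in some order, satisfy
$$
f(u)=R+i,\qquad f(v)=R+i+1,\qquad g(u)\leq j .
$$

Exactly one step of $c$ uses an edge of $H_{ij}$. Indeed, if $g(v_s)\leq j$, then $|s-t|\leq R$ because $t$ is
isolated, and $|s-t|\leq j<R$ by \eqref{eq:locgeo}. Moreover, $f(v_{s'})=R+s'-t$ for all $s'$ with
$|s'-t|\leq R$. So the only such step is the one from $v_{t+i}$ to $v_{t+i+1}$.

Let $U$ be a set of cells whose boundaries add up to $c$. By what precedes, the boundary of some $\sigma\in U$ has
an odd number of steps in $H_{ij}$. In particular, $\sigma$ has a vertex $u$ with $f(u)=R+i$ and $g(u)\leq j$. If
$g\leq j$ on all the vertices of $\sigma$, then these steps would be exactly the steps of $\partial\sigma$ between
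$\{f\leq R+i\}$ and its complement, and their number would be even. So $\sigma$ has a vertex where $g>j$. As $g$
changes by at most $1$ along an edge, $\sigma$ has a vertex where $g=j$.

A cell has at most $p$ vertices, so it is obtained in this way for at most $p^2$ pairs $(i,j)$. There are at
least $R^2/2$ pairs, whence $|U|\geq R^2/(2p^2)$.
\end{proof}

We now encode the elements of $\cW$. For a sequence $y_a,\ldots,y_b$ in $G$, let $I(y_a,\ldots,y_b)$ be the set
formed by its terms and by all vertices of all geodesics between two consecutive terms. Let $\cY$ be the set of
$(y_0,\ldots,y_{2M})\in G^{2M+1}$ such that $d(y_{j-1},y_j)\leq\ell$ for all $j\in[2M]$ and, for every odd $j$,
\begin{equation}\label{eq:near}
d\big(y_j,I(y_0,\ldots,y_{j-1})\big)\leq R+1\qquad\hbox{and}\qquad
d\big(y_j,I(y_{j+1},\ldots,y_{2M})\big)\leq R+1 .
\end{equation}

\begin{lemma}\label{le:decomp}
For every $(x,w)\in\cW$, there are times $0=t_0\leq t_1\leq\cdots\leq t_{2M}=q$, with $t_j-t_{j-1}\leq\ell$, such
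that $(v_{t_0},\ldots,v_{t_{2M}})\in\cY$. The resulting map from $\cW$ to $\cY$ is injective.
\end{lemma}

\begin{proof}
We set $t_{2i}=\min(i\ell,q)$ for $0\leq i\leq M$. Let $j$ be odd, and write $a=t_{j-1}$ and $b=t_{j+1}$. We
define $t_j$ as the largest time in $[a,b]$ at which $c$ is within distance $R$ of $\{v_0,\ldots,v_a\}$. We claim
that $v_{t_j}$ is within distance $R+1$ of $\{v_b,\ldots,v_q\}$.

This is clear if $t_j=b$. Otherwise, let $t=t_j+1\leq b$. We have $d(v_s,v_t)>R$ for all $s\leq a$, and in
particular $t>R$. If $t\geq q-R$, then $d(v_t,v_q)\leq R$ and the claim holds. If $t<q-R$, we use that $t$ is not
isolated: there is $s$ with $|s-t|>R$ and $d(v_s,v_t)\leq R$. We have just excluded $s\leq a$, and
\eqref{eq:locgeo} excludes $s\in[a,b]$. Thus $s>b$, which proves the claim.

Between two consecutive times $t_i$, the path $c$ is a geodesic. Hence, with $y_i=v_{t_i}$, we have
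$\{v_0,\ldots,v_a\}\subset I(y_0,\ldots,y_{j-1})$ and $\{v_b,\ldots,v_q\}\subset I(y_{j+1},\ldots,y_{2M})$. This
gives \eqref{eq:near}.

Finally, let $x_j$ be the position at time $t_j$ of the geodesic from $x$ to $xw$. Then $x_0=x$ is the lift of
$y_0$ in $\cD$, and $x_j$ is the only lift of $y_j$ in $B(x_{j-1},\ell)$. So the sequence $(y_j)$ determines $x$
and $xw$.
\end{proof}

\subsection{Factorization of the resolvent}\label{subsec:res}

In this subsection and in Lemma \ref{le:sum} below, the configuration is arbitrary and fixed. The resolvent
$$
\cG(\zeta)=(1-\zeta\tilde T)^{-1}
$$
is holomorphic on a neighbourhood of the closed unit disc, and $\|\cG(\zeta)\|\leq(1-\rho)^{-1}$ for
$|\zeta|\leq1$. For a finite set $B\subset\Lambda$, let $P_B$ be the orthogonal projection onto $\ell^2(B;V)$.
For $x,y\in\Lambda$ and $|\zeta|=1$, we define the weight
$$
h_\zeta(x,y)=\|P_{B(x,R)}\,\cG(\zeta)\,P_{B(y,R)}\|_{\mathrm{HS}},
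$$
where $\|\cdot\|_{\mathrm{HS}}$ is the Hilbert--Schmidt norm. A vertex belongs to at most $\Delta^R$ balls
$B(y,R)$, and $P_{B(x,R)}$ has rank at most $D\Delta^R$. Therefore
\begin{equation}\label{eq:l2}
\sum_{y\in\Lambda}h_\zeta(x,y)^2\leq\Delta^R\,\|P_{B(x,R)}\cG(\zeta)\|_{\mathrm{HS}}^2
\leq\frac{D\Delta^{2R}}{(1-\rho)^2}=:H .
\end{equation}
In the same way, $\sum_xh_\zeta(x,y)^2\leq H$.

\begin{lemma}\label{le:factor}
Let $x_0,\ldots,x_{2M}$ be vertices which appear in this order on a geodesic of $X(\Lambda)$, repetitions being
allowed. Then
$$
\|(\tilde T^k)_{x_0x_{2M}}\|\leq2^{2M}\int_{|\zeta|=1}\ \prod_{j=1}^{2M}h_\zeta(x_{j-1},x_j)\ \frac{|d\zeta|}{2\pi}.
$$
\end{lemma}

\begin{proof}
We start with two general facts. Assume that $\rho|\zeta|<1$, and write $\cG=\cG(\zeta)$. Let $P=P_B$ for a finite
set $B$, and $Q=1-P$. If $\psi=(1-\zeta\tilde T)\xi$, then
$$
2\,\mathrm{Re}\langle\psi,\cG\psi\rangle-\|\psi\|^2=\|\xi\|^2-\|\zeta\tilde T\xi\|^2\geq0 .
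$$
Hence $P\cG P$ is invertible on the range of $P$, its inverse is holomorphic in $\zeta$, and
\begin{equation}\label{eq:inv}
\|(P\cG P)^{-1}\|\leq2 .
\end{equation}
Next, we have the Schur complement formula
\begin{equation}\label{eq:schur}
\cG-\cG P(P\cG P)^{-1}P\cG=\sum_{i\geq0}\zeta^i\,Q(\tilde TQ)^i .
\end{equation}
Indeed, the left-hand side $Y$ satisfies $PY=YP=0$ and $Q(1-\zeta\tilde T)Y=Q$. So it is the inverse of
$1-\zeta Q\tilde TQ$ on the range of $Q$.

Set $y=x_{2M}$, $R_0=\lceil\delta\log_2(2Lk)\rceil+L+1$ and $B_j=B(x_j,jR_0)$ for $0\leq j<2M$. In particular
$B_0=\{x_0\}$. Since $M=O(1)$, we have $2MR_0\leq R\leq Lk$. Let $1\leq j<2M$. We claim that every sequence
$u_0,\ldots,u_i$ in $\Lambda$, with $i\leq k$, $u_0\in B_{j-1}$, $u_i=y$ and steps of length at most $L$, has a
term in $B_j$.

To see this, join $x_{j-1}$ to $u_0$, and each term to the next one, by geodesics. We obtain a path of length at
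most $2Lk$ from $x_{j-1}$ to $y$. By (H2), it has a vertex $u$ with $d(u,x_j)\leq R_0-L$. If $u$ is on the first
geodesic, then $d(u_0,x_j)\leq(j-1)R_0+R_0$ and $u_0\in B_j$. Otherwise, $u$ is within distance $L$ of a term of
the sequence, and this term is in $B_j$.

Write $P_j=P_{B_j}$ and $P_y=P_{\{y\}}$. We apply \eqref{eq:schur} with $P=P_j$, and we multiply by $P_{j-1}$ on
the left and by $P_y$ on the right. By the claim, the terms with $i\leq k$ vanish. Thus, as power series in $\zeta$,
$$
P_{j-1}\cG P_y=(P_{j-1}\cG P_j)(P_j\cG P_j)^{-1}\,P_j\cG P_y+O(\zeta^{k+1}).
$$
We iterate this identity and find, with the product taken in increasing order of $j$,
$$
P_0\cG P_y=\Big(\prod_{j=1}^{2M-1}(P_{j-1}\cG P_j)(P_j\cG P_j)^{-1}\Big)P_{2M-1}\cG P_y+O(\zeta^{k+1}).
$$
The coefficient of $\zeta^k$ on the left is $(\tilde T^k)_{x_0y}$. It is therefore the coefficient of $\zeta^k$ in
the product on the right, which we bound by Cauchy's formula on the unit circle. It remains to use \eqref{eq:inv}
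and the inclusions $B_j\subset B(x_j,R)$.
\end{proof}

\subsection{Trace method}\label{subsec:sum}

The function $h_\zeta$ is invariant under simultaneous left translation by $\Lambda_n$. So, for two elements of $G$
at distance at most $\ell$, we may define $h_\zeta$ by using any two lifts at distance at most $\ell$. The bound
\eqref{eq:l2} and its analogue in the first variable remain valid on $G$, for sums over such pairs.

\begin{lemma}\label{le:sum}
Uniformly in the configuration and in $|\zeta|=1$,
$$
\sum_{y\in\cY}\ \prod_{j=1}^{2M}h_\zeta(y_{j-1},y_j)\leq Ne^{O(R)}.
$$
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, the sum is at most $(\Sigma_0\Sigma_1)^{1/2}$, where
$$
\Sigma_0=\sum_{y\in\cY}\ \prod_{j\ \mathrm{even}}h_\zeta(y_{j-1},y_j)^2\qquad\hbox{and}\qquad
\Sigma_1=\sum_{y\in\cY}\ \prod_{j\ \mathrm{odd}}h_\zeta(y_{j-1},y_j)^2 .
$$
By (H1), the geodesics between two vertices of $X(G)$ at distance at most $\ell$ cover at most
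$(\ell+1)\Delta^\delta$ vertices. Hence each of the two conditions in \eqref{eq:near} leaves at most
$\Theta=2M(\ell+1)\Delta^{\delta+R+1}$ possibilities for $y_j$.

To bound $\Sigma_0$, we choose $y_0,y_1,\ldots,y_{2M}$ in this order. There are $N$ choices for $y_0$. For odd
$j$, the first condition in \eqref{eq:near} leaves at most $\Theta$ choices for $y_j$. For even $j$, the sum of
$h_\zeta(y_{j-1},y_j)^2$ over $y_j$ is at most $H$. Thus $\Sigma_0\leq N(\Theta H)^M$.

To bound $\Sigma_1$, we go in the reverse order. There are $N$ choices for $y_{2M}$. For odd $j$, the second
condition in \eqref{eq:near} leaves at most $\Theta$ choices for $y_j$, and then the sum of
$h_\zeta(y_{j-1},y_j)^2$ over $y_{j-1}$ is at most $H$. Thus $\Sigma_1\leq N(\Theta H)^M$ as well.

Since $M=O(1)$ and $\Theta H=e^{O(R)}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trace}]
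We split the sum \eqref{eq:unfold} according to the deterministic set $\cW$. For $(x,w)\in\cW$, we apply Lemma
\ref{le:factor} to the positions of the geodesic from $x$ to $xw$ at the times given by Lemma \ref{le:decomp}.
The map $\cW\to\cY$ is injective, so Lemma \ref{le:sum} gives, for every configuration,
$$
\sum_{(x,w)\in\cW}|\tr\,(\tilde T^k)_{x,xw}|\leq D\,2^{2M}Ne^{O(R)}=Ne^{O(R)}.
$$

Let now $(x,w)\notin\cW$. We have
$$
(\tilde T^k)_{x,xw}=\sum z_{\gamma_1}\cdots z_{\gamma_k}\,W_\omega(x\Lambda_n,\gamma_1\cdots\gamma_k),
$$
where the sum is over the sequences of words such that $\bar\gamma_1\cdots\bar\gamma_k=w$. The word
$\gamma_1\cdots\gamma_k$ defines a path of length at most $Lk$ from $x$ to $xw$ in $X(\Lambda)$. Together with the
geodesic, it forms a closed path of length at most $2Lk$. By (H3) and Lemma \ref{le:area}, the image $c$ in
$X(G)$ of the path defined by $\gamma_1\cdots\gamma_k$ satisfies
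$$
\Area(c)\geq\Area(c(x,w))-2\delta Lk\geq\frac{R^2}{2p^2}-2\delta Lk .
$$
Lemma \ref{le:avg} then yields
$$
\sum_{(x,w)\notin\cW}|\dE\tr\,(\tilde T^k)_{x,xw}|
\leq ND\Big(\sum_\gamma|z_\gamma|\Big)^k\,2^{Lk}\,3^{2\delta Lk-R^2/(2p^2)} .
$$
Since $R^2\geq k^{4/3}$, the right-hand side is at most $N$ for $n$ large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:norm}]
Let first $z$ be as in Subsection \ref{subsec:over}, and let $\veps>0$. The matrix $T$ is self-adjoint and $k$ is
even, so $\|T\|^k\leq\tr T^k$. By Proposition \ref{prop:trace} and Markov's inequality,
$$
\dP(\|T\|\geq1+\veps)\leq Ne^{O(k^{2/3})}(1+\veps)^{-k}.
$$
If $2\alpha\log(1+\veps)>\beta+1$, this is at most $N^{-\beta}$ for $n$ large enough.

For a general $z\in\dC[\Gamma]$, set $t=\|\lambda(z)\|+\veps/2$. The element $z'=z^*z/t^2$ is self-adjoint and
$\|\lambda(z')\|<1$. If $\|\pi_\omega(z)\|\geq\|\lambda(z)\|+\veps$, then $\|\pi_\omega(z')\|\geq1+\veps/t$. We
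conclude by applying the previous bound to $z'$.
\end{proof}

\section{Proofs of auxiliary results}\label{sec:aux}

\subsection{Proof of Lemma \ref{le:local}}

Consider
$$
\mu=\frac1{4|S|}\sum_{s\in S}(2e+s+s^{-1})\in\dC[\Lambda].
$$
For a unitary representation $\theta$, the operator $\theta(\mu)$ is positive, and for a unit vector $\xi$,
$$
1-\langle\xi,\theta(\mu)\xi\rangle=\frac1{4|S|}\sum_{s\in S}\|\theta(s)\xi-\xi\|^2 .
$$
By property (T), there is $c>0$ such that $\|\theta(\mu)\|\leq1-c$ for every $\theta$ without non-zero invariant
vector. For $q\geq1$, we write $\mu^q=\frac1m\sum_{i=1}^mg_i$ with $m=(4|S|)^q$, repetitions being allowed. Then
(i) holds for all large $q$.

By the Gilbert--Varshamov bound \cite[Chapter 1]{MS}, for large $m$ there are subspaces of $\dF_2^m$ with minimal
weight at least $m/100$ and dimension at least $(1-h-o(1))m$, where $h$ is the binary entropy of $1/100$. Since
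$h<0.09<1/6$, (ii) also holds for all large $q$. \qed

\subsection{Proof of Lemma \ref{le:product}}

Let $G=G_n$. For $x\in G$, let $l_x$ be the linear form $b\mapsto b(x,1)$ on $\cC(G)$. We say that $I\subset G$
is \emph{free} if the forms $l_x$, $x\in I$, are linearly independent. By \eqref{eq:rank}, there is a free set
$I$ with $|I|\geq2|G|/3$. All its translates $gI$ are free, because $G$ acts linearly on $\cC(G)$. For
$U\subset G$, the average of $|gI\cap U|$ over $g\in G$ is $|I||U|/|G|$. It follows that
\begin{equation}\label{eq:hall}
\dim\mathrm{span}\{l_x:x\in U\}\geq2|U|/3\qquad\hbox{for all }U\subset G .
\end{equation}

We now use the Rado--Horn theorem \cite{Horn}: a finite family of vectors can be partitioned into three linearly
independent subfamilies as soon as, for all $q$, every subfamily of $q$ vectors spans a space of dimension at
least $q/3$. By \eqref{eq:hall}, it applies to the family which contains two copies of $l_x$ for each $x\in G$.
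The two copies fall in different parts. We obtain three free sets $I_1,I_2,I_3$ such that every $x\in G$ belongs
to exactly two of them. With $I_4=I_1$, the sets $U_t=I_t\cap I_{t+1}$, $t\in[3]$, form a partition of $G$.

Since $I_t$ is free, there is a linear map $\Psi_t:\dF_2^G\to\cC(G)$ such that $(\Psi_tf)(x,1)=f(x)$ for all $f$
and all $x\in I_t$. We set $\Psi_4=\Psi_1$ and
$$
E_tf=\Psi_t(\mathbf 1_{U_t}f),\qquad E'_tf'=\Psi_{t+1}(\mathbf 1_{U_t}f').
$$
If $x\in U_t$, then $(E_tf)(x,1)(E'_tf')(x,1)=f(x)f'(x)$. If $x\notin U_t$, then $x$ still belongs to $I_t$ or to
$I_{t+1}$, and the corresponding factor vanishes. We sum over $t\in[3]$ and obtain the lemma. \qed

\begin{thebibliography}{99}

\bibitem{ALW} N.~Alon, A.~Lubotzky and A.~Wigderson.
Semi-direct product in groups and zig-zag product in graphs: connections and applications.
In {\em Proc. 42nd IEEE FOCS}, 2001.

\bibitem{Ancona} A.~Ancona.
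Positive harmonic functions and hyperbolicity.
In {\em Potential theory, surveys and problems}, Lecture Notes in Math. 1344. Springer, 1988.

\bibitem{BHV} B.~Bekka, P.~de la Harpe and A.~Valette.
{\em Kazhdan's property (T)}. Cambridge University Press, 2008.

\bibitem{BL} Y.~Bilu and N.~Linial.
Lifts, discrepancy and nearly optimal spectral gap.
{\em Combinatorica}, 26, 2006.

\bibitem{BK} B.~Blackadar and E.~Kirchberg.
Generalized inductive limits of finite-dimensional $C^*$-algebras.
{\em Math. Ann.}, 307, 1997.

\bibitem{BC} C.~Bordenave and B.~Collins.
Eigenvalues of random lifts and polynomials of random permutation matrices.
{\em Ann. of Math. (2)}, 190, 2019.

\bibitem{BH} M.~Bridson and A.~Haefliger.
{\em Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem{Burger} M.~Burger.
Kazhdan constants for $\mathrm{SL}(3,\dZ)$.
{\em J. Reine Angew. Math.}, 413, 1991.

\bibitem{CWS} I.~Chatterji, D.~Witte Morris and R.~Shah.
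Relative property (T) for nilpotent subgroups.
{\em Doc. Math.}, 23, 2018. arXiv:1702.01801.

\bibitem{CGTV} C.-F.~Chen, J.~Garza-Vargas, J.~Tropp and R.~van Handel.
A new approach to strong convergence. arXiv:2405.16026.

\bibitem{CM} B.~Collins and C.~Male.
The strong asymptotic freeness of Haar and deterministic matrices.
{\em Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 47, 2014.

\bibitem{CT} Y.~Cornulier and R.~Tessera.
A characterization of relative Kazhdan property T for semidirect products with abelian groups.
{\em Ergodic Theory Dynam. Systems}, 31, 2011.

\bibitem{FK} Z.~F\"uredi and J.~Koml\'os.
The eigenvalues of random symmetric matrices.
{\em Combinatorica}, 1, 1981.

\bibitem{GKMP} D.~Gao, S.~Kunnawalkam Elayavalli, A.~Manzoor and G.~Patchell.
A new source of purely finite matricial fields. arXiv:2603.24502.

\bibitem{GKM} D.~Gao, S.~Kunnawalkam Elayavalli and M.~Mj.
Strongly converging unitary representations for extensions by exact groups. arXiv:2607.29571.

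\bibitem{Gromov} M.~Gromov.
Hyperbolic groups. In {\em Essays in group theory}. Springer, 1987.

\bibitem{HT} U.~Haagerup and S.~Thorbj{\o}rnsen.
A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group.
{\em Ann. of Math. (2)}, 162, 2005.

\bibitem{Horn} A.~Horn.
A characterization of unions of linearly independent sets.
{\em J. London Math. Soc.}, 30, 1955.

\bibitem{LM} L.~Louder and M.~Magee.
Strongly convergent unitary representations of limit groups.
{\em J. Funct. Anal.}, 288, 2025.

\bibitem{MS} F.~J.~MacWilliams and N.~J.~A.~Sloane.
{\em The theory of error-correcting codes}. North-Holland, 1977.

\bibitem{Magee} M.~Magee.
Strong convergence of unitary and permutation representations of discrete groups. arXiv:2503.21619.

\bibitem{MPvH} M.~Magee, D.~Puder and R.~van Handel.
Strong convergence of uniformly random permutation representations of surface groups. arXiv:2504.08988.

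\bibitem{MdlS} M.~Magee and M.~de la Salle.
$\mathrm{SL}_4(\mathbf Z)$ is not purely matricial field. arXiv:2312.03220.

\bibitem{MT} M.~Magee and J.~Thomas.
Strongly convergent unitary representations of right-angled Artin groups. arXiv:2308.00863.

\bibitem{MOP} S.~Mohanty, R.~O'Donnell and P.~Paredes.
Explicit near-Ramanujan graphs of every degree. In {\em Proc. 52nd ACM STOC}, 2020.

\bibitem{OW} R.~O'Donnell and X.~Wu.
Explicit near-fully X-Ramanujan graphs. In {\em Proc. 61st IEEE FOCS}, 2020.

\bibitem{SS} M.~Sipser and D.~Spielman.
Expander codes. {\em IEEE Trans. Inform. Theory}, 42, 1996.

\bibitem{Tanner} R.~M.~Tanner.
A recursive approach to low complexity codes. {\em IEEE Trans. Inform. Theory}, 27, 1981.

\bibitem{Wang} P.~S.~Wang.
On isolated points in the dual spaces of locally compact groups. {\em Math. Ann.}, 218, 1975.

\end{thebibliography}

\end{document}
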